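\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{amsfonts,amssymb,times}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Ball{\overline{\mathbb{B}}{}^p}
\newcommand\Ccal{\mathcal{C}}
\newcommand\Gcal{\mathcal{G}}
\newcommand\Hcal{\mathcal{H}}
\newcommand\Kcal{\mathcal{K}}
\newcommand\Lcal{\mathcal{L}}
\newcommand\Ncal{\mathcal{N}}
\newcommand\eps{\epsilon}
\newcommand\wh{\widehat}
\newcommand\dist{\mathrm{dist}}
\newcommand\tr{\mathrm{tr}}
\newcommand\Hess{\mathrm{Hess}}
\newcommand\gen{\mathrm{gen}}

\begin{document}

\begin{center}
{\bf\LARGE Minimal submanifolds fill $p$-convex hulls}
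\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{5mm}

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace{0.1cm}
Let $2\le p<n$. We prove that a point belongs to the $p$-convex hull of a compact set $K$ in $\R^n$, or in any strongly $p$-convex Riemannian manifold, if and only if it lies on bounded complete minimal $p$-dimensional submanifolds of bounded curvature whose entire boundary is arbitrarily close to $K$ (see Theorem \ref{th:hull}). We establish Poletsky's disc formula for $p$-plurisubharmonic functions on every Riemannian manifold (see Theorem \ref{th:disc}). We also show that the compact sets in $\R^n$ which obey the maximum principle for minimal varieties are limits of smooth minimal submanifolds (see Theorem \ref{th:sets}), and we obtain approximation by proper minimal submanifolds in mean-convex domains (see Theorem \ref{th:proper}).

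\smallskip
\noindent{\bf Keywords}\hspace{0.1cm} minimal submanifold, $p$-convex hull, $p$-plurisubharmonic function, disc formula.

\smallskip
\noindent{\bf MSC (2020):}\hspace{0.1cm} 53A10; 53C42, 32U05, 35D40.}
\end{quote}

\section{Introduction}\label{sec:intro}

A basic question about minimal submanifolds is which points they can reach when their boundary is confined to a given set. The maximum principle provides an outer bound, the $p$-convex hull of Harvey and Lawson \cite{HL1}. We show here that this bound is sharp in every dimension and codimension. More generally, smooth minimal submanifolds govern the theory of $p$-plurisubharmonic functions in the same way as analytic discs govern pluripotential theory; see Theorems \ref{th:hull}, \ref{th:disc}, and \ref{th:sets}.

Throughout the paper, $X$ is a smooth Riemannian $n$-manifold without boundary, not necessarily complete, and $2\le p<n$. Submanifolds are immersed and have dimension $p$. A smooth function $u$ on $X$ is {\em $p$-plurisubharmonic} if $\tr_P\Hess_u\ge0$ for every tangent $p$-plane $P$, and {\em strongly} so if the inequality is always strict. The {\em $p$-convex hull} of a compact set $K\subset X$ is
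\[
 \wh K_p=\{x\in X: u(x)\le \max_K u\ \text{ for all smooth $p$-plurisubharmonic $u$ on $X$}\}.
\]
We call $X$ {\em strongly $p$-convex} if it has a smooth strongly $p$-plurisubharmonic exhaustion function. Examples are $\R^n$, its $p$-convex domains, and all Cartan--Hadamard manifolds.

A submanifold $M$ with boundary $bM$ is {\em complete} if it is a complete metric space in the induced metric. For an immersion $F\colon\Ball\to X$ of the closed unit ball of $\R^p$, we denote by $\omega_F$ the image under $F$ of the harmonic measure at $0$ of the induced metric.

The following is our main result.

\begin{theorem}\label{th:hull}
Let $K$ be a compact set in a strongly $p$-convex manifold $X$, and let $W\Subset X$ be an open set containing $\wh K_p$. For a point $x\in X$, the following are equivalent.
\begin{itemize}
\item[\rm (a)] $x\in\wh K_p$.
\item[\rm (b)] For every open set $U\supset K$ there is a connected complete minimal submanifold $M\subset W$ with bounded second fundamental form such that $x\in M$ and $bM\subset U$.
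\item[\rm (c)] For every open set $U\supset K$ and every $\eta>0$ there is a minimal immersion $F\colon\Ball\to W$ with $F(0)=x$ and $\omega_F(U)>1-\eta$.
\end{itemize}
\end{theorem}

Harvey and Lawson proved that compactly supported minimal currents with boundary in $K$ lie in $\wh K_p$ \cite[Theorem 4.11]{HL1}. The published converses of which we are aware concern surfaces in Euclidean spaces. For $p=2$, the equivalence of (a) and (c) is due to Drinovec Drnov\v sek and Forstneri\v c \cite{DF} in $\R^3$, and to Alarc\'on, Drinovec Drnov\v sek, Forstneri\v c, and L\'opez \cite[Corollary 5.6]{ADFL} in $\R^n$. Their proofs use holomorphic null curves. As they point out in \cite[Remark 5.7]{ADFL}, this limits the method to $p=2$, so it misses the mean-convex hull $\wh K_{n-1}$ when $n>3$.

Condition (b), in which no part of the boundary is exceptional, appears to be new even for surfaces in $\R^3$. Control of the whole boundary was asked for in \cite[Problem 5.8]{ADFL}, with $M$ a disc. Some topology is unavoidable, however. Let $K$ consist of thin solid tori around the boundary circles of a symmetric piece of a catenoid. The waist lies in $\wh K_2$, while a minimal disc with boundary in $K$ stays in the convex hull of one of the tori.

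An upper semicontinuous function $u\colon X\to\R\cup\{-\infty\}$ is called $p$-plurisubharmonic if, whenever a smooth function $\chi$ satisfies $\chi\ge u$ near $x$ and $\chi(x)=u(x)$, we have $\tr_P\Hess_\chi(x)\ge0$ for all $p$-planes $P\subset T_xX$. Our second result requires no hypothesis on $X$.

\begin{theorem}[Disc formula]\label{th:disc}
Let $\phi\colon X\to\R\cup\{-\infty\}$ be an upper semicontinuous function on a Riemannian manifold. Then
\[
 u(x)=\inf\Big\{\int\phi\,d\omega_F:\ F\colon\Ball\to X\ \text{a minimal immersion},\ F(0)=x\Big\}
\]
is the largest $p$-plurisubharmonic function on $X$ which is not greater than $\phi$.
\end{theorem}

This is the counterpart of the theorem of Poletsky \cite{Po} and Bu and Schachermayer \cite{BS} on plurisubharmonic envelopes, in the generality given to it by Rosay \cite{Ro}. For $p=2$ and domains in $\R^n$ it is \cite[Theorem 5.3]{ADFL}; see \cite{DF} for $n=3$.

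Theorem \ref{th:hull} comes from a statement about general closed sets. Following White \cite{Wh}, we say that a locally closed set $Z\subset X$ is a {\em $(p,0)$-set} if, whenever the restriction to $Z$ of a smooth function $f$ has a local maximum at $z$, we have $\tr_P\Hess_f(z)\le0$ for some $p$-plane $P\subset T_zX$. These are the minimal varieties in the viscosity sense. They include the supports of all stationary $p$-varifolds \cite{Wh}, hence singular minimal cones and soap films.

\begin{theorem}\label{th:sets}
Let $K\subset Z$ be compact sets in $X$, and assume that there is a smooth strongly $p$-plurisubharmonic function near $Z$. Then $Z\setminus K$ is a $(p,0)$-set if and only if, for every $x\in Z$ and all open sets $U\supset K$ and $W\supset Z$, there is a connected complete minimal submanifold $M\Subset W$ with bounded second fundamental form such that $x\in M$ and $bM\subset U$.
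\end{theorem}

In particular, such a set $Z$ is a Hausdorff limit of finite unions of smooth minimal submanifolds with boundaries near $K$. One cannot ask for $M$ to be compact in Theorem \ref{th:sets}; see Example \ref{ex:pinwheel}.

The method also gives a version of \cite[Theorem 1.1]{ADFL} in all dimensions. It applies to every smoothly bounded mean-convex domain in $\R^n$, in view of \cite[Theorem 1.2]{ADFL}.

\begin{theorem}\label{th:proper}
Let $X$ be strongly $(n-1)$-convex. Let $\Sigma\subset X$ be a compact connected minimal submanifold with nonempty boundary which has a nowhere vanishing normal field along $b\Sigma$. Then $\Sigma$ can be approximated, smoothly on compacts in its interior, by properly immersed minimal submanifolds of $X$ without boundary.
\end{theorem}

The normal field exists for balls, for two-sided hypersurfaces, and whenever $n\ge2p$. Unlike in \cite{ADFL}, we do not control the topology, and we obtain completeness only when $X$ is complete.

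All four theorems rest on a gluing result, Theorem \ref{th:glue}, which takes the place of the Riemann--Hilbert method. Here is the idea. We close up a compact minimal submanifold along its boundary, at the price of creating mean curvature there. This mean curvature, which need not be small, is then cancelled by the pull of a large number of tiny catenoidal necks. Each neck leads to a new minimal submanifold, tangent to the first one and otherwise at our disposal. The old boundary disappears, and only the boundaries of the new pieces remain. A new piece has very little effect on its parent, so the operation can be repeated infinitely often with necks of one fixed size. This yields the curvature bound. The operation shows that the set swept out by minimal submanifolds with boundary in a given open set is $p$-convex in the viscosity sense, and a comparison argument then leads to Theorems \ref{th:hull} and \ref{th:sets} (see Section \ref{sec:hull}). The necks also capture almost all of the harmonic measure, which gives Theorem \ref{th:disc} (see Section \ref{sec:disc}).

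Several ingredients have a history. Connected sums through small catenoids were studied by Mazzeo, Pacard, and Pollack \cite{MPP}, and the linear analysis on higher dimensional catenoids by Fakhi and Pacard \cite{FP}. Necks act as point sources for the Jacobi operator in the doubling constructions of Kapouleas \cite{Ka} and of Butscher and Pacard \cite{BP}. Aryan and McWeeney \cite{AM} used gluing to construct nonproper minimal hypersurfaces of infinite topology and unbounded curvature. The absorption of harmonic measure by many small holes is the crushed ice effect of Rauch and Taylor \cite{RT}.

\section{Sheets and catenoids}\label{sec:prelim}

This section collects the building blocks of the construction.

\subsection{The mean curvature operator}
Let $F\colon M\to X$ be an immersion, with mean curvature vector $H_F$, and let $V$ be a vector field along $F$, not necessarily normal. We transport the mean curvature vector of $\exp_FV$ back to $F$ along geodesics and project it to the normal bundle of $F$. The result is denoted by $\Hcal_F(V)$. If $V$ is $C^1$ small, then $\exp_FV$ is minimal if and only if $\Hcal_F(V)=0$.

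In local coordinates, $\Hcal_F(V)$ is affine in $(D^2F,D^2V)$, with coefficients depending smoothly on $(F,DF,V,DV)$. Its linearization at $V=0$ has the form
\begin{equation}\label{eq:L}
 \Lcal_FV=a_0\,D^2V+a_1\,D^2F\,DV+a_2\,D^2F\,V+a_3\,DV+a_4V,
\end{equation}
where the $a_k$ are smooth functions of $(F,DF)$. The coefficients $a_0,a_1$ involve no derivatives of the metric of $X$, and $a_2,a_3,a_4$ vanish for the Euclidean metric. On normal fields, $\Lcal_F$ is the Jacobi operator $L$, the sum of the normal Laplacian and a symmetric term of order zero. If $F$ is minimal, then $\Lcal_F$ annihilates tangent fields.

\subsection{Sheets}
Let $G$ be the bundle of unoriented tangent $p$-planes of $X$. The Gauss lift of a submanifold $S$ is denoted by $\gamma_S\colon S\to G$.

\begin{definition}
A {\em sheet} is a compact connected submanifold $S$, together with an interior point $o$ and a smoothly bounded compact region $A\subset\mathring S\setminus\{o\}$, such that $H_S$ is supported in $\mathring A$. We call $A$ the {\em active region}. We require that $A$ and $bS$ are not both empty, and that $S$ extends past $bS$ as a minimal submanifold. The sheet is {\em minimal} if $A=\emptyset$, and it is {\em tangent to} $j\in G$ if $\gamma_S(o)=j$.
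\end{definition}

We write $J_o$ for the space of $1$-jets of normal fields at $o$, and $j^1_ou$ for the jet of $u$.

\begin{lemma}\label{lem:onto}
For every sheet there is a finite dimensional space $E_0$ of smooth normal fields supported in $\mathring A$ such that, for $0<\beta<1$, the map
\[
 C^{2,\beta}\times E_0\ni(u,g)\longmapsto(Lu-g,\,j^1_ou)\in C^{0,\beta}\times J_o
\]
has a bounded right inverse. This holds uniformly for all immersions $C^{10}$ close to $S$.
\end{lemma}

\begin{proof}
Embed $S$ in a closed connected $p$-manifold $\wh S$. Extend the normal bundle and $L$ to $\wh S$, keeping $L$ self-adjoint and of Laplace type. Right hand sides are extended by reflection in a collar of $bS$, followed by a cutoff. Let $O=\mathring A$ if $A\ne\emptyset$, and $O=\wh S\setminus S$ otherwise.

For $q>p$, the map $u\mapsto(Lu,j^1_ou)$ from $W^{2,q}(\wh S)$ to $L^q(\wh S)\times J_o$ is Fredholm. Suppose that $(\varphi,\mu)$ annihilates its range and all pairs $(g,0)$ with $g\in C_c^\infty(O)$. Then $L\varphi=0$ on the connected set $\wh S\setminus\{o\}$, and $\varphi=0$ on $O$. Unique continuation \cite{Ar} gives $\varphi=0$, and hence $\mu=0$. Thus finitely many pairs $(g,0)$ span the cokernel. The lemma follows from the Schauder estimates and the openness of right invertibility.
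\end{proof}

\begin{lemma}\label{lem:perturb}
{\rm (a)} Let $S$ be a sheet tangent to $j_0$. Every $j$ near $j_0$ is tangent to a sheet $S_j$, where $S_j\to S$ smoothly as $j\to j_0$. The $S_j$ are bounded in every $C^k$ norm and are minimal outside a fixed compact subset of $\mathring A$. If $S$ is minimal, the metric of $X$ may be perturbed at the same time.

{\rm (b)} Let $(x,P)\in G$, and let $q\colon P\to P^\perp$ be a traceless quadratic map. For small $t>0$ there is a minimal disc tangent to $(x,P)$ which, in normal coordinates at $x$, is the graph of $q+O(t^3)$ over the ball of radius $t$ in $P$.
\end{lemma}

\begin{proof}
For a minimal sheet, (a) follows from Lemma \ref{lem:onto} and the implicit function theorem on a slightly larger sheet, together with interior regularity. In general, choose a smoothly bounded region in $\mathring A$ whose interior contains the support of $H_S$. Apply the minimal case to the component of its complement which contains $o$, and cut off the perturbation inside $\mathring A$.

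In (b), the graph of $q$ has zero mean curvature at $x$. After rescaling the disc to unit size, its mean curvature is $O(t^2)$ in $C^{0,\beta}$. The implicit function theorem at the flat disc gives a correction of size $O(t^2)$ with vanishing $1$-jet at the center. Now scale back.
\end{proof}

We call a sheet {\em foldable} if it has a nowhere vanishing normal field $\nu$ along its boundary. Let $\Sigma$ be a foldable minimal sheet. Take two copies of $\Sigma$ and join their boundaries by $b\Sigma\times I$. Here $I$ is a small immersed arc in the plane spanned by the outer conormal and $\nu$, which leaves the origin along the conormal axis and returns along the same axis. The result is a sheet without boundary, the {\em fold} of $\Sigma$. Its active region can be placed in any neighborhood of $b\Sigma$.

Two distinct $p$-planes in $T_xX$ are {\em adjacent} if they span a $(p+1)$-plane. Any two $p$-planes are joined by a finite chain of adjacent ones.

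\begin{lemma}[Turning the tangent plane]\label{lem:turn}
Let $\Sigma$ be a minimal sheet tangent to $(x,P)$, let $\mathcal O\subset G$ be a neighborhood of $(x,P)$, and let $Q$ be adjacent to $P$. There is a sheet $S$ tangent to $(x,Q)$ such that $\gamma_S(A)\subset\mathcal O$, the region $A$ separates $o$ from $bS$, and near its boundary $S$ consists of two copies of $\Sigma$.
\end{lemma}

\begin{proof}
We use normal coordinates at $x$ and let $y$ denote the projection to $P$. In $P+Q$ there is a catenoid with ends parallel to $P$ which is tangent to $Q$ at the origin; see the formula for its normal in Subsection \ref{ss:cat}. For large $R$, its ends are graphs over $\{R/2\le|y|\le4R\}$ of slope $O(1/R)$ and height $O(\log R)$. Fix such an $R$ and dilate the coordinates by $1/t$. As $t\to0$, the rescaled metric tends to the Euclidean one and $\Sigma$ tends to $P$.

By Lemma \ref{lem:perturb}(a), the piece $\{|y|\le4R\}$ of the catenoid perturbs to a minimal submanifold which is still tangent to $(x,Q)$. Interpolate each of its ends with a copy of $\Sigma$ over $\{R\le|y|\le2R\}$, and let $A$ consist of the two annuli $\{R/2\le|y|\le3R\}$. Then $\gamma_S(A)\subset\mathcal O$ if first $R$ is large and then $t$ is small.
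\end{proof}

The next lemma allows us to replace submanifolds of any topology by balls.

\begin{lemma}\label{lem:balls}
Let $\Sigma$ be a minimal sheet. There are immersions $F_k\colon\Ball\to\Sigma$ with $F_k(0)=o$ such that $\omega_{F_k}$ converges weakly to the harmonic measure of $\Sigma$ at $o$.
\end{lemma}

\begin{proof}
Triangulate $\Sigma$ with $o$ interior to a $p$-simplex, and remove from $\mathring\Sigma$ the $(p-2)$-skeleton. What remains is an open handlebody with handles of index $0$ and $1$. Its universal cover is a tree of such handles, so it is exhausted by smooth closed balls $B_k$ containing a fixed lift of $o$ in their interiors. Let $F_k$ be the projection of $B_k$ to $\Sigma$.

The skeleton is polar. Hence, Brownian motion from $o$ lifts almost surely to the cover, up to the time when it reaches $b\Sigma$. The exit times from $B_k$ increase to this time, so the projected exit points converge almost surely to the exit point from $\Sigma$.
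\end{proof}

\subsection{The catenoid}\label{ss:cat}
Write $(y,z)\in\R^p\times\R^{n-p}$ and $r=|y|$. Let $\Gamma(y)$ be the standard fundamental solution on $\R^p$, with $\Delta\Gamma=\delta_0$. The unit catenoid $\Ccal$ with unit axis $\nu\in\R^{n-p}$ is parametrized by
\[
 (r(s)\theta,\,t(s)\nu),\qquad r^{p-1}=\cosh((p-1)s),\quad t'=r^{2-p},\quad t(0)=0,
\]
where $(s,\theta)\in\R\times\mathbb S^{p-1}$. We call $\{s\le0\}$ its {\em lower} half and $\{s\ge0\}$ its {\em upper} half. The normal bundle is spanned by $N=(-r^{1-p}\theta,\tanh((p-1)s)\nu)$ and by the constant vertical vectors orthogonal to $\nu$. On the $N$-component the Jacobi operator is
\begin{equation}\label{eq:J}
 r^{-p}\partial_s(r^{p-2}\partial_s)+r^{-2}\Delta_\theta+p(p-1)r^{-2p}.
\end{equation}
On the other components it is the same operator without the last term. In the next lemma, $|\cdot|_0$ is the local $C^{0,1/2}$ norm on unit balls, and derivatives on the ends are taken with respect to $y$.

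\begin{lemma}\label{lem:cat}
Let $T\ge2$.

{\rm (a)} Let $f$ be a normal field on $\Ccal$, supported in $\{r\le T\}$, with $|f|_0\le r^{-p}$. There are a vector field $V$ along $\Ccal\cap\{r\le3T\}$ and a Killing field $\Xi$ of $\R^n$, both linear in $f$, such that $\Lcal_\Ccal V=f$, the coefficients of $\Xi$ are bounded independently of $T$, and
\begin{equation}\label{eq:cat}
\begin{aligned}
 |D^kV|_0&\le C_\beta T^\beta r^{2-p-k}&&\text{on the lower half},\\
 |D^k(V-\Xi)|_0&\le C_\beta T^\beta r^{2-p-k}&&\text{on the upper half}
\end{aligned}
\end{equation}
for $k\le2$ and every $\beta>0$.

{\rm (b)} For $\xi\in\R^{n-p}$ with $|\xi|\le1$ there is such a pair $(V,\Xi)$, linear in $\xi$, with $\Lcal_\Ccal V=0$ and $|D^k(V-(0,\Gamma\xi))|_0\le C_\beta T^\beta r^{3-2p-k}$ on the lower half.
\end{lemma}

\begin{proof}
We treat each normal component separately and expand in spherical harmonics.

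Consider first the harmonics of degree at least two, on which $-\Delta_\theta\ge2p$. Let $J$ be the operator \eqref{eq:J} with $\Delta_\theta$ replaced by $-2p$. Then
\[
 J(r^{2-p})=2(p-1)r^{2-3p}-2p\,r^{-p}\le-2r^{-p}.
\]
Let $v$ solve our equation on $\{r\le4T\}$ with zero boundary values. The function $m(s)=\|v(s,\cdot)\|_{L^2}$ satisfies $Jm\ge-Cr^{-p}$ where $m>0$. Looking at a maximum of $m/r^{2-p}$ we get $m\le Cr^{2-p}$. The same argument gives uniqueness, and hence existence.

In degrees zero and one we have an ordinary differential equation, which we solve with zero Cauchy data at $s=0$. The homogeneous equation has a solution $h$ which is the normal component of a Killing field. In degree zero this is a vertical translation, and $|h|\asymp1$ for $|s|\ge1$. In degree one it is a rotation, and $|h|\asymp r$ for $|s|\ge1$. The Wronskian $\mathcal W=r^{p-2}(hv'-h'v)$ satisfies
\[
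 \mathcal W'=r^pfh=O(|h|),\qquad (v/h)'=\mathcal W\,r^{2-p}h^{-2}.
\]
Integrating, we find bounded constants $c_\pm$ such that $v=c_\pm h+O((1+|s|)^2r^{2-p})$ for $\pm s\ge0$. (If $p=2$ and the degree is zero, take $c_\pm=0$.) We subtract $c_-h$ from $v$.

Summing, we obtain a normal solution which is $O(r^{2-p}\log^2T)$ on the lower half. On the upper half it differs by the same amount from the normal part of a Killing field $\Xi$. Add the tangent part of $\Xi$, cut off to the upper end; this does not affect the equation. The $C^{2,\beta}$ estimates on balls of radius comparable to $r$, with $\beta$ small, bound the derivatives in \eqref{eq:cat}. The $C^{2,1/2}$ estimates on unit balls, applied after subtracting the Taylor polynomial of degree one, bound their H\"older seminorms.

For (b), use the rotationally symmetric homogeneous solutions with $\mathcal W=1$. On the lower end they equal $h\int r^{2-p}h^{-2}ds$. For a suitable constant of integration, this is a nonzero multiple of $\Gamma$ up to $O(r^{4-3p}\log r)$. It remains to note that $N$ is vertical up to $O(r^{1-p})$, and to treat the upper half as before.
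\end{proof}

\section{The gluing theorem}\label{sec:glue}

The following is the main technical result of the paper.

\begin{theorem}\label{th:glue}
Let $U\subset X$ be open and $\Kcal\subset G$ be compact. Call a sheet {\em admissible} if $bS\subset U$ and $\gamma_S(A)\subset\mathring\Kcal$. Assume that for each $j\in\Kcal$ we are given an admissible sheet tangent to $j$.

Then, for every admissible sheet $S_0$ there is a connected complete minimal submanifold $M\Subset X$, with bounded second fundamental form and with $bM\subset U$, which is tangent to $\gamma_{S_0}(o)$ at an interior point. It can be chosen to approximate $S_0$ smoothly on any compact set disjoint from the active region. If the given sheets are minimal, then $M$ is compact.
\end{theorem}

The submanifold $M$ will be a tree of arbitrarily small perturbations of $S_0$ and of the given sheets, joined by small necks. We work with sheets that are slightly enlarged past their boundaries, and we remove the added collars at the end.

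\subsection{Conventions}
By Lemma \ref{lem:perturb} and compactness, there is a finite list of the given sheets such that every $j\in\Kcal$ is tangent to a small perturbation $S_j$ of one of them. We add $S_0$ to the list. We can arrange that the $S_j$ lie well inside a $C^{10}$ neighborhood $\Ncal$ of the list with two properties. Lemma \ref{lem:onto} holds uniformly in $\Ncal$, and for $S\in\Ncal$ the sets $S$, $bS$, $\gamma_S(A)$ stay in fixed compact subsets of $X$, $U$, $\mathring\Kcal$, respectively. We shall refer to all members of $\Ncal$ as sheets.

On each sheet of the list, fix a closed disc $B$ around $o$ and smoothly bounded compact regions
\[
 A'\Subset A\Subset A_1\Subset A_2\Subset\mathring S\setminus B
\]
such that the sheet and its perturbations $S_j$ are minimal near $S\setminus\mathring A'$. (These regions are empty if $A$ is.) The component of $S_j\setminus\mathring A'$ containing $o$ is a minimal sheet, called the {\em truncation} of $S_j$. We may assume that Lemma \ref{lem:onto} holds uniformly for the truncations too.

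Given a small $\eps>0$, set
\[
 d=\eps^{1-1/p},\qquad\sigma=\sqrt{\eps d}.
\]
Thus $\eps\ll\sigma\ll d$ and $d^p=\eps^{p-1}$. The necks will have size about $\eps$ and spacing about $d$. We write $a\lesssim b$ if $a\le C_\beta\eps^{-\beta}b$ for every $\beta>0$, with constants depending only on the choices made so far. The letter $\kappa$ stands for $\eps^c$, where $c=c(p,n)>0$ may be decreased finitely many times.

For a tensor $T$, we let $|T|_0(x)$ be its supremum plus $\eps^{1/2}$ times its $C^{0,1/2}$ seminorm, on a coordinate ball around $x$ of radius comparable to $\eps$. Set $|T|_k=\sum_{l\le k}|D^lT|_0$. Finally, $\chi_\rho(y)=\chi_1(y/\rho)$ is a radial cutoff function which equals $1$ for $|y|\le\rho$ and $0$ for $|y|\ge2\rho$.

A normal field $f$ on a sheet is called {\em bounded} if $|f|_0\lesssim1$. It is called {\em weakly small} if in addition $|\int\langle f,\varphi\rangle|\lesssim\kappa\|\varphi\|_{C^1}$ for all $\varphi$.

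\begin{lemma}\label{lem:sheet}
On each sheet in $\Ncal$, and on each truncation, there is a linear operator $f\mapsto(u,g)$ with $Lu=f+g$, $j^1_ou=0$, and $g\in E_0$. If $f$ is bounded, then $|u|_2+|g|_0\lesssim1$. If $f$ is weakly small, then also $|u|_1+|g|_0\lesssim\kappa$.
\end{lemma}

\begin{proof}
We work on the closed manifold $\wh S$ from the proof of Lemma \ref{lem:onto}; the extension of $f$ preserves both properties. Let $u_1=(L-\Lambda)^{-1}f$ for a large constant $\Lambda$. Since $\|f\|_{C^{0,\beta}}\le C\eps^{-\beta}\sup|f|_0$ for all small $\beta$, we have $\|u_1\|_{C^2}\lesssim1$. The Schauder estimate at scale $\eps$, applied to $u_1$ minus its Taylor polynomial of degree one, gives $|u_1|_2\lesssim1$.

If $f$ is weakly small, then $\|u_1\|_{L^2}^2\le C|\int\langle f,u_1\rangle|\lesssim\kappa$, and interpolation gives $|u_1|_1\lesssim\kappa$. By Lemma \ref{lem:onto} we can solve $Lu_2=-\Lambda u_1+g$ and $j^1_ou_2=-j^1_ou_1$, with $\|u_2\|_{C^{2,1/2}}+|g|_0\le C\|u_1\|_{C^1}$. Set $u=u_1+u_2$.
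\end{proof}

\subsection{Grafting}
Let $S\in\Ncal$ have $A\ne\emptyset$ and be minimal near $A_1\setminus\mathring A$. Let $H^A$ equal $H_S$ on $A$ and zero elsewhere. Divide $A$ into cells of diameter at most $Cd$, each containing two disjoint balls of radius $5d$. The centers $x_i$ of these balls are called {\em sites}. At each site we use Fermi coordinates $(y,z)$, in which $S=\{z=0\}$, normal graphs are graphs over $y$, and the metric is Euclidean at the origin.

Identify the normal spaces within a cell by parallel transport. Choose normal vectors $\xi_i$ with $d^p\le|\xi_i|\le Cd^p$ such that the two vectors of each cell add up to the integral of $H_S$ over that cell. Let $\Ccal_i$ be the catenoid with vertical axis whose lower end is a graph $z=\tau_i(y)$ asymptotic to $\Gamma(y)\xi_i$. Its waist radius $\eps_i$ is comparable to $\eps$. Its upper end is the graph of $h_i-\tau_i$, where $h_i$ is a constant vector with $|h_i|\lesssim\eps$. For $2\eps_i\le|y|\le1$ we have
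\begin{equation}\label{eq:tau}
 |D^k\tau_i|\lesssim d^p|y|^{2-p-k},\qquad
 |D^k(\tau_i-\Gamma\xi_i)|\lesssim(\eps/|y|)^{2p-2}d^p|y|^{2-p-k}.
\end{equation}

The function $\Delta(\chi_d\Gamma)$, taken on $y\ne0$, is supported in $\{d\le|y|\le2d\}$ and has integral $-1$. Hence the field
\[
 f=-H^A-\sum_i\xi_i\,\Delta(\chi_d\Gamma)
\]
is bounded, and its integral over each cell is $\lesssim d^{p+1}$. So $f$ is weakly small. Take the solution given by Lemma \ref{lem:sheet} and multiply it by a fixed cutoff function which equals $1$ near $A$ and is supported in $\mathring A_1$. The result $u$ satisfies
\begin{equation}\label{eq:u}
 |u|_1+|Lu-f|_0\lesssim\kappa,\qquad|u|_2\lesssim1,\qquad\int_{S\setminus A}|D^2u|\lesssim\kappa.
\end{equation}
For the last estimate, note that before the cutoff we have $Lu=0$ off $A$. Hence $|D^2u|\lesssim\min\{1,\kappa\,\dist(\cdot,A)^{-2}\}$ there.

Let $\ell_i$ be the Taylor polynomial of degree one of $u$ at $x_i$. We replace $S$ by the normal graph of $u$, modified near each site to
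\[
 z=u+\chi_\sigma(\ell_i-u)+\chi_d\tau_i,\qquad|y|\ge\sigma.
\]
We call $(y,z-\ell_i(y))$ the {\em neck coordinates}. In these coordinates the metric of $X$ has bounded derivatives, and it is Euclidean up to an error $\lesssim\kappa$ within distance $C\sqrt d$ of the origin. The graph continues smoothly as $\Ccal_i\cap\{|y|\le\sigma\}$, which we attach.

The horizontal plane $j$ at the point $(0,h_i)$ of the neck coordinates is close to $\gamma_S(x_i)$, so $j\in\Kcal$. The truncation of $S_j$ is called a {\em child} of $S$. Near $o$ it is the graph of $h_i+q_i(y)$, where $q_i=O(|y|^2)$. We fix $r_0>0$ such that this description is valid for $|y|\le2r_0$ and this part of the child lies in $B$. We replace this part by the graph of
\[
 h_i+(1-\chi_\sigma)q_i-\chi_{\sqrt d}\,\tau_i,\qquad|y|\ge\sigma,
\]
which fits the upper end of $\Ccal_i$. This completes the {\em grafting} of $S$. Note that $S$ has been changed only in $\mathring A_1$.

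\subsection{Models}
The {\em model of height $0$} is the truncation of $S_0$. A {\em model of height $k+1$} is obtained from one of height $k$ as follows. Each truncation of generation $k$ which comes from a sheet with $A\ne\emptyset$ is replaced by a full sheet in $\Ncal$, agreeing with it on $B$ and minimal near $A_1\setminus\mathring A$. This sheet is then grafted. All estimates below are independent of the height.

Let $F\colon M\to X$ be a model. The {\em neck} $N_i$ is the part $\{|y|\le4d\}$ of $M$ around $\Ccal_i$, both ends included. On $M$ we use the charts of the sheets, the coordinate $y$ on the ends of the necks, and a rescaled fixed atlas of $\Ccal$ near the waists. Define a weight by
\[
 w=\max\{1,(d/|y|)^p\}\ \text{ on the necks},\qquad w=1\ \text{ elsewhere}.
\]
Then $|D^2F|_0\lesssim w$. A normal field $f$ along $F$ is called {\em negligible} if $|f|_0\lesssim\kappa w$. In particular, a bounded field supported where $|y|\le2\sigma$ is negligible.

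By \eqref{eq:tau} and \eqref{eq:u}, on the part of $M$ which comes from a sheet $S$ we have $|F-S|_1\lesssim\kappa$ and $|D^2(F-S)|_0\lesssim w$. On $N_i$ we have $|F-\Ccal_i|_1\lesssim\kappa$ and $|D^2(F-\Ccal_i)|_0\lesssim1$. We identify fields having the same components, and we compute $\Lcal_{\Ccal_i}$ in the Euclidean metric of the neck coordinates. Then \eqref{eq:L} gives, on these two parts respectively,
\begin{align}
 |\Lcal_FV-\Lcal_SV|_0&\lesssim\kappa\big(|D^2V|_0+w|V|_1\big)+|D^2(F-S)|_0\,|V|_1,\label{eq:compS}\\
 |\Lcal_FV-\Lcal_{\Ccal_i}V|_0&\lesssim\kappa\big(|D^2V|_0+w|DV|_0\big)+|DV|_0+w|V|_0.\label{eq:compC}
\end{align}
The same inequalities hold pointwise.

\begin{lemma}\label{lem:error}
After grafting $S$, the mean curvature is negligible over $A_1$, on the new necks, and on the children.
\end{lemma}

\begin{proof}
Where $|y|\le2\sigma$, comparison with $\Ccal_i$ gives $|H_F|_0\lesssim1+\kappa w$, which is negligible. On the rest of $A_1$ we expand the mean curvature around $S$. Up to negligible terms,
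\[
 H_F=H^A+Lu+\sum_i\Delta(\chi_d\tau_i),
\]
and this is negligible by \eqref{eq:tau} and \eqref{eq:u}. A child is minimal, so on it $H_F=-\Delta(\chi_{\sqrt d}\,\tau_i)$ up to negligible terms. By \eqref{eq:tau}, $\Delta\tau_i$ is negligible for $|y|\ge\sigma$, and the terms from the cutoff are $\lesssim d^{p/2}$.
\end{proof}

\subsection{The linearized equation}
For a vector field $V$ and a normal field $f$ along a model, define functions on $M$ by
\[
 [V]=|V|_1+w^{-1}|D^2V|_0,\qquad[f]=w^{-1}|f|_0.
\]
Since $|D^2F|_0\lesssim w$, the structure of $\Hcal_F$ shows that
\begin{equation}\label{eq:quad}
 [\Hcal_F(V)-\Hcal_F(V')-\Lcal_F(V-V')]\lesssim([V]+[V'])\,[V-V']
\end{equation}
as long as $[V]$ and $[V']$ are at most a positive power of $\eps$. Divide each neck along its waist, and let $\gen(x)$ be the generation of the sheet to which $x\in M$ then belongs. For $\lambda>1$, put $\|\cdot\|_\lambda=\sup_M\lambda^{-\gen}[\,\cdot\,]$.

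\begin{proposition}\label{prop:inverse}
There is a choice of $\kappa=\eps^c$ such that, for $\lambda=\kappa^{-1/10}$ and all small $\eps$, the operator $\Lcal_F$ of any model has a linear right inverse $\mathcal P$ with $\|\mathcal Pf\|_\lambda\le\lambda^2\|f\|_\lambda$. The field $\mathcal Pf$ has vanishing $1$-jet at the point $o$ of $S_0$, and it is normal on $S\setminus B$ for every childless sheet $S$. The same holds for every smaller $c>0$.
\end{proposition}

\begin{proof}
We pass between the normal bundles of $F$, of the sheets, and of the catenoids by projection, which causes only negligible errors. Write $f=\sum_Sf_S+\sum_if_i$, where $f_i=\chi_df$ on $N_i$, and $f_S$ is supported on the part of $S$ where $w=1$. We treat the sheets in order of generation. When we reach $S$, its parent will have added a bounded field to $f_S$. By linearity, we normalize so that $|f_S|_0\le1$ and $|f_i|_0\le w$ on the necks leading to the children of $S$.

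\smallskip
\noindent{\em Claim. There is a field $V_S$, linear in these data and supported on $S$, on these necks, and on the discs $B$ of the children, such that $[V_S]\lesssim1$ and the residual $f_S+\sum_if_i-\Lcal_FV_S$ is the sum of a negligible field and of bounded fields on the children.}
\smallskip

We first define an extension operator $E$. Let $u$ be a normal field on $S$ with $|u|_2\lesssim1$ and $j^1_ou=0$. Let $Eu$ have the same components as $u$ in Fermi coordinates, with two modifications. Near a site we use $u+\chi_\sigma(\ell-u)$, where $\ell$ is the Taylor polynomial of degree one of $u$. We continue this through the neck and over the child as $\chi_{r_0}\cdot(0,\ell(y))$. Near $o$, if $S$ has a parent, we use the components of $(1-\chi_\sigma)u$ in the coordinates of the incoming neck.

Then $[Eu]\lesssim1$. Near $o$ we have $|u|_1\lesssim|y|$, and $F=S$ for $|y|\ge2\sqrt d$. So $\Lcal_FEu-Lu$ is negligible on $B$ by \eqref{eq:compS}. We now build $V_S$ as a sum of fields chosen in four steps.

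\smallskip
\noindent{\em Step 1: the sheet.} Apply Lemma \ref{lem:sheet} to $f_S$ and take the field $Eu$. If $S$ is childless, then $g=0$ and the claim follows. Otherwise, the residual is $\lesssim w$ on the necks $N_i$, negligible on $B$, and bounded on the rest of $S$ and of the children. By \eqref{eq:compS} and the last estimate in \eqref{eq:u}, its integral norm over $S\setminus(A\cup B)$ is $\lesssim\kappa$.

\smallskip
\noindent{\em Step 2: the necks.} On $N_i$, multiply the residual by $\chi_d$ and apply Lemma \ref{lem:cat}(a), rescaled by $\eps_i$, with $T=2d/\eps_i$. This gives $V$ and $\Xi$. On the lower half $|D^kV|_0\lesssim|y|^{2-k}w$, and on the upper half the same holds for $V-\Xi$. Moreover, $|\Xi|_0\lesssim|y|$ and $[\Xi]\lesssim1$ along $\Ccal_i$. We take the field
\begin{equation}\label{eq:cut}
 \chi_{2d}V\ \text{ on the lower half},\qquad\chi_{2d}(V-\Xi)+\chi_{r_0}\Xi\ \text{ on the upper half}.
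\end{equation}
By \eqref{eq:compC}, replacing $\Lcal_{\Ccal_i}$ by $\Lcal_F$ costs a negligible error on the lower half, and an error $\lesssim1+\kappa w$ on the upper half. Cut the latter off where $w$ is about $1/\kappa$; we may assume that this happens in $\{|y|\ge2\sigma\}$. This splits it into a negligible field and a bounded field on the child. The cutoffs in \eqref{eq:cut} produce bounded fields on the child and in $A$.

Apart from the terms allowed in the claim, the residual is now a bounded field $e$ on $S$ with $\int_{S\setminus A}|e|\lesssim\kappa$.

\smallskip
\noindent{\em Step 3: the forces.} In each cell choose one site, and let $\xi$ be the integral of $e$ over the cell. Then $|\xi|\lesssim d^p=\eps^{p-1}$. Lemma \ref{lem:cat}(b), rescaled, gives a solution of $\Lcal_{\Ccal_i}V=0$ with the bounds of Step 2. Its leading term on the lower end is $(\Gamma+c_i)\xi$, where $c_i=0$ if $p>2$ and $c_i=O(|\log\eps|)$ if $p=2$. Take again the field \eqref{eq:cut}. Up to allowed terms, it subtracts from $e$ the bounded field $\xi\,\Delta(\chi_{2d}(\Gamma+c_i))$, whose integral is $-\xi$. We therefore use it with the opposite sign. The new residual $e'$ has integral $\lesssim d^{p+1}$ over each cell and equals $e$ off $A$. Hence $e'$ is weakly small.

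\smallskip
\noindent{\em Step 4: the sheet again.} Apply Lemma \ref{lem:sheet} to $e'$ and take $Eu'$. This time $|u'|_1+|g'|_0\lesssim\kappa$ and $|u'|_2\lesssim1$. By \eqref{eq:compS}, $\Lcal_FEu'-e'$ is negligible on $S$ outside the balls $\{|y|\le2\sigma\}$. In those balls it is $\lesssim1+\kappa w$, hence negligible. On the children it is negligible because the polynomials $\ell$ are $\lesssim\kappa$. This proves the claim.

\smallskip
Now fix $\kappa$ and put $\mathcal Qf=\sum_SV_S$. Assume that $\|f\|_\lambda\le1$. Let $a_S$ be the size of the data at a sheet $S$ of generation $k$, before normalization, and let $S'$ be its parent. Then $a_S\le\Lambda(\lambda^{k+1}+a_{S'})$ for a number $\Lambda\lesssim1$. Since $2\Lambda\le\lambda$ for small $\eps$, induction gives $a_S\le2\Lambda\lambda^{k+1}$. At any point of $M$, only the sheet containing the point and the parent of that sheet contribute. Hence
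\[
 \|\mathcal Qf\|_\lambda\lesssim\lambda,\qquad\|\Lcal_F\mathcal Qf-f\|_\lambda\lesssim\kappa\lambda.
\]
The operator $\mathcal P=\mathcal Q(\Lcal_F\mathcal Q)^{-1}$ has the stated properties.
\end{proof}

\subsection{Proof of Theorem \ref{th:glue}}
Fix $\kappa$ such that Proposition \ref{prop:inverse} holds and the error in Lemma \ref{lem:error} is at most $\kappa w$. We construct models $F_k$ of height $k$ and fields $V_k$ such that
\[
 \Hcal_{F_k}(V_k)=0,\qquad[V_k]\le\kappa\lambda^4.
\]
On each sheet $D$ of generation $k$, we also require that $[V_k]\le2\kappa\lambda^3$ and that $V_k$ be normal on $D\setminus B$. We start with $V_0=0$.

Assume that $F_k$ and $V_k$ are given. The important point is to choose the next generation according to the actual solution, so that errors do not accumulate. Let $D$ be a sheet of generation $k$ which is the truncation of a sheet $S$ with $A\ne\emptyset$. On $D\setminus B$, the normal field $V_k$ is $C^2$ small and solves the minimal surface system. By interior regularity, all its derivatives are $O(\kappa\lambda^3)$ on compacts in $\mathring D\setminus B$. Set $V_k=0$ on the other components of $S\setminus\mathring A'$.

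Let $\vartheta$ be a fixed cutoff function supported in $\mathring A_2\setminus A'$ and equal to $1$ near $A_1\setminus\mathring A$. The sheet
\[
 S^\sharp=\exp_S(\vartheta V_k)
\]
belongs to $\Ncal$ and is minimal near $A_1\setminus\mathring A$. Replace each such $D$ by $S^\sharp$ and graft it. This defines $F_{k+1}$.

Define a field $V$ along $F_{k+1}$ as follows. It vanishes over the regions $A_1$ of generation $k$, on the new necks, and on the new children. On the corresponding regions $A_2\setminus A_1$ it is determined by $\exp_{S^\sharp}V=\exp_SV_k$, so $[V]\le C\kappa\lambda^3$ there. Elsewhere $V=V_k$. Then $\Hcal_{F_{k+1}}(V)$ vanishes except on the sets listed in Lemma \ref{lem:error}, and there it is the mean curvature of the model. These sets have generation $k$ or $k+1$, so
\[
 \|\Hcal_{F_{k+1}}(V)\|_\lambda\le\kappa\lambda^{-k}.
\]

By \eqref{eq:quad} and Proposition \ref{prop:inverse}, the map
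\[
 V'\longmapsto-\mathcal P\big(\Hcal_{F_{k+1}}(V+V')-\Lcal_{F_{k+1}}V'\big)
\]
has Lipschitz constant $\lesssim\kappa\lambda^6$ on the ball $\|V'\|_\lambda\le2\kappa\lambda^{2-k}$. It is therefore a contraction of this ball. Let $V'$ be its fixed point, and set $V_{k+1}=V+V'$. Then $\Hcal_{F_{k+1}}(V_{k+1})=0$ and
\begin{equation}\label{eq:decay}
 [V']\le2\kappa\lambda^{3}\,\lambda^{\gen-(k+1)}.
\end{equation}
At a given point, the corrections \eqref{eq:decay} of all stages add up to at most $4\kappa\lambda^3$, and the passage from $S$ to $S^\sharp$ occurs only once. Hence $[V_{k+1}]\le C\kappa\lambda^3\le\kappa\lambda^4$. On the new generation $V_{k+1}=V'$, so the remaining requirements hold as well. The induction thus proceeds with one fixed $\eps$.

On each sheet the models eventually stabilize, and the fields $V_k$ converge in $C^{2,1/2}$ by \eqref{eq:decay}. The limit defines a minimal submanifold $M$, which is smooth by elliptic regularity. Its second fundamental form is $\lesssim w\le C/\eps$. Its metric is uniformly close to that of the limit model. That metric is complete, since each sheet has finitely many children and the distance from $o$ to the sites is bounded below. The other assertions follow from the choice of $\Ncal$, the jet condition in Proposition \ref{prop:inverse}, and interior estimates. If the given sheets are minimal, the construction stops at height one. \qed

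\section{Proof of Theorems \ref{th:hull}, \ref{th:sets}, and \ref{th:proper}}\label{sec:hull}

For an open set $\Omega\subset X$, let $\Omega^*$ be the set of all interior points of foldable minimal sheets in $X$ with boundary in $\Omega$.

\begin{lemma}\label{lem:star}
The set $\Omega^*$ is open and contains $\Omega$. Every $p$-plane at a point of $\Omega^*$ is tangent to a foldable minimal sheet with boundary in $\Omega$. The closed set $Y=X\setminus\Omega^*$ has the following property.
\begin{itemize}
\item[$(*)$] If $f$ is smooth, $f|_Y$ has a local maximum at $x$, and $df(x)\ne0$, then $\tr_P\Hess_f(x)\le0$ for every $p$-plane $P\subset\ker df(x)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Gcal\subset G$ be the set of planes tangent to foldable minimal sheets with boundary in $\Omega$. By Lemma \ref{lem:perturb}, it is open and contains all planes over $\Omega$. Suppose that $S$ is a foldable sheet with $bS\subset\Omega$ and $\gamma_S(A)\subset\Gcal$. The compact case of Theorem \ref{th:glue}, with $\Kcal\subset\Gcal$ a compact neighborhood of $\gamma_S(A)$, shows that $\gamma_S(o)\in\Gcal$.

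Applying this to the sheets of Lemma \ref{lem:turn}, we see that $\Gcal$ is closed under adjacency. So it consists of all planes over $\Omega^*$. Applying it to the fold of a minimal sheet with boundary in $\Omega^*$, we get $\Omega^{**}=\Omega^*$.

Suppose that $(*)$ fails, with $\tr_P\Hess_f(x)=2pc>0$. The quadratic map
\[
 q(y)=\big(c|y|^2-\tfrac12\Hess_f(x)(y,y)\big)\,\nabla f(x)/|\nabla f(x)|^2,\qquad y\in P,
\]
is traceless. On the boundary of the disc given by Lemma \ref{lem:perturb}(b) we have $f=f(x)+ct^2+O(t^3)$. For small $t$ this boundary misses $Y$. Hence $x\in\Omega^{**}=\Omega^*$, a contradiction.
\end{proof}

We next show that a set with property $(*)$ which misses a $(p,0)$-set stays at a definite distance from it.

\begin{lemma}\label{lem:gap}
Let $K\subset Z$ be compact sets such that $Z\setminus K$ is a $(p,0)$-set, and let $\psi$ be smooth and strongly $p$-plurisubharmonic near $Z$. For every open set $U'\supset K$ there is a $\delta>0$ such that $\dist(Y,Z)\ge\delta$ for every closed set $Y$ which satisfies $(*)$ and misses $Z\cup U'$.
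\end{lemma}

\begin{proof}
We choose a large constant $C$ and then a small $\delta_0>0$, as specified below. The closed $\delta_0$-neighborhood of $Z$ should be compact, that of $K$ should lie in $U'$, and $\delta_0$ should be less than the injectivity radius along $Z$. Put $\delta=\delta_0\exp(-C\,\mathrm{osc}_Z\psi)$. If $\dist(Y,Z)<\delta$, then
\[
 f(z,y)=\log\dist(z,y)-C\psi(z)
\]
has a local minimum on $Z\times Y$ at a point $(z_0,y_0)$ with $0<\rho:=\dist(z_0,y_0)<\delta_0$. In particular, $z_0\notin K$.

We use normal coordinates at $z_0$ and $y_0$, and apply the theorem on sums \cite[Theorem 3.2]{CIL} to the zero functions on the locally compact sets $Z$ and $Y$. For every $\eta>0$, it gives symmetric forms $Q_1,Q_2$ with
\begin{equation}\label{eq:sums}
 Q_1\oplus Q_2\le\Hess_f(z_0,y_0)+\eta I.
\end{equation}
Here $(d_zf,Q_1)$ is a limit of pairs $(dh,\Hess_h)$, taken at points tending to $z_0$ at which smooth functions $h$ have a local minimum on $Z$. The same holds for $(d_yf,Q_2)$ and $Y$.

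Let $\xi$ be the unit tangent of the geodesic from $z_0$ to $y_0$, along which we identify tangent spaces by parallel transport. Then $\nabla_yf=\xi/\rho$, so $(*)$ gives $\tr_{P'}Q_2\ge0$ for every $p$-plane $P'\perp\xi$.

If $h$ has a local minimum with value $0$ on $Z\setminus K$, then so does $h-\Lambda h^2$ for every $\Lambda$. Using the $(p,0)$ property and letting $\Lambda\to\infty$, we find a $p$-plane in $\ker dh$ on which $\Hess_h$ has nonnegative trace. In the limit we obtain a $p$-plane $P\perp\xi+C\rho\nabla\psi$ with $\tr_PQ_1\ge0$.

Let $e_1,\ldots,e_p$ be an orthonormal basis of $P$, and let $e_i'$ be the projection of $e_i$ to $\xi^\perp$. Since $\langle e_i,\xi\rangle=O(C\rho)$, there are orthonormal vectors $v_i\perp\xi$ with $|v_i-e_i'|=O(C^2\rho^2)$. By the second variation formula, the Hessian of $\dist$ in the direction $(e_i,v_i)$ is at most $|v_i-e_i'|^2/\rho+C_0\rho$, where $C_0$ depends only on the curvature near $Z$. Evaluating \eqref{eq:sums} on the vectors $(e_i,v_i)$ and using the concavity of the logarithm, we get
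\[
 0\le O(C^4\rho^2)+pC_0-C\,\tr_P\Hess_\psi(z_0)+2p\eta.
\]
This is impossible if $C$ is large and then $\delta_0$ and $\eta$ are small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sets}]
Assume that $Z\setminus K$ is a $(p,0)$-set. We replace $X$ by $W$ and $U$ by $U\cap W$. Choose an open set $U'$ with $K\subset U'\Subset U$, and let $\delta$ be given by Lemma \ref{lem:gap}. Let $Z'\Subset X$ be the open $\delta/2$-neighborhood of $Z$, and put $\Omega=Z'\cup U'$. Lemmas \ref{lem:star} and \ref{lem:gap} show that $\overline{Z'}\subset\Omega^*$.

Let $\Kcal$ be the set of all $p$-planes over $\overline\Omega$. A plane over $\overline{Z'}$ is tangent to a foldable minimal sheet with boundary in $\Omega$, and the fold of this sheet is admissible. A plane over $\overline{U'}$ is tangent to a small minimal disc in $U$, which is admissible too. Theorem \ref{th:glue}, applied to one of these sheets at $x$, gives $M$.

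For the converse we use the following observation. Let $M$ be as in the theorem. Then every point of $\overline M\setminus\overline U$ is an interior point of a minimal disc contained in $\overline M$. Indeed, by completeness and the curvature bound, the nearby points of $M$ are centers of minimal graphs of uniform size, and a subsequence of these converges. Consequently, a strongly $p$-plurisubharmonic function has no local maximum on $\overline M$ outside $\overline U$.

Suppose now that $f|_Z$ has a local maximum at $x\notin K$, and that $f$ is strongly $p$-plurisubharmonic on a small closed ball $B'$ around $x$ which misses $K$. We may assume that $f<f(x)$ on $Z\cap bB'$. Choose $U$ with $\overline U\cap B'=\emptyset$, and $W$ such that $f<f(x)$ on $\overline W\cap bB'$. Then the maximum of $f$ on $\overline M\cap B'$ contradicts the observation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:hull}]
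Let $\psi$ be a strongly $p$-plurisubharmonic exhaustion function, and let $u$ be any smooth $p$-plurisubharmonic function. If (b) holds, the above observation applied to $u+\eta\psi$ with $\eta\to0$ gives $u(x)\le\sup_Uu$. If (c) holds, the same inequality follows from $u(x)\le\int u\,d\omega_F$, since $u$ is bounded on $W$. So each of these conditions implies (a).

For the converse, we first check that $Z\setminus K$ is a $(p,0)$-set, where $Z=\wh K_p$. This is the usual argument for the local maximum principle on hulls. If it fails, there are a point $z\in Z$, a closed ball $B'$ around $z$ which misses $K$, and a strongly $p$-plurisubharmonic function $f$ on $B'$ with $f(z)>0$ and $f<0$ on $Z\cap bB'$. Let $\theta$ be a smooth convex nondecreasing function which vanishes exactly on $(-\infty,0]$. The function $v$ which equals $\theta\circ f$ on $B'$ and zero elsewhere is smooth and $p$-plurisubharmonic on a neighborhood of $Z$.

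Let $\chi$ be a cutoff function supported in this neighborhood and equal to $1$ near $Z$. The support of $d\chi$ is covered by finitely many sets $\{u_k>0\}$, where $u_k$ is strongly $p$-plurisubharmonic on $X$ and negative on $K$. For large $C$, the function $\chi v+C\sum\theta\circ u_k$ is $p$-plurisubharmonic on $X$, zero on $K$, and positive at $z$. This contradicts $z\in\wh K_p$. Theorem \ref{th:sets} now gives (a)$\Rightarrow$(b).

To obtain (c), we use the submanifold $M$ constructed in Section \ref{sec:glue}. Define $t\colon M\to[0,\infty)$ as follows. It is zero on the first sheet. On a sheet of generation $k\ge1$ it equals $k-\chi_{r_0}(y)$, where $y$ is the coordinate of the incoming neck, and it is constant on each neck. Then $t$ is an exhaustion function with bounded Laplacian. Since $\Delta_M\psi$ has a positive lower bound, $t-C\psi$ is superharmonic for large $C$.

Let $M_k\subset M$ be a smoothly bounded compact connected domain containing $\{t\le k\}$. As $\psi$ is bounded on $M$, the harmonic measure of $bM_k\setminus bM$ at $x$ is $O(1/k)$. Lemma \ref{lem:balls}, applied to $M_k$, gives (c).
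\end{proof}

\begin{example}\label{ex:pinwheel}
We show that $M$ cannot always be compact in Theorem \ref{th:sets}. Let $a_1,a_2,a_3$ be the vertices of a triangle in $\R^2$, indexed cyclically. Prolong the side $[a_i,a_{i+1}]$ past $a_i$ to a segment $I_i=[b_i,a_{i+1}]$. In the flat manifold $X=\R^2\times\mathbb T^{p-1}$, let $Z=\bigcup_iI_i\times\mathbb T^{p-1}$ and $K=\{b_1,b_2,b_3\}\times\mathbb T^{p-1}$. Each point of $Z\setminus K$ is interior to one of the minimal submanifolds $I_i\times\mathbb T^{p-1}$, so $Z\setminus K$ is a $(p,0)$-set. The squared norm on $\R^2$ is strongly $p$-plurisubharmonic on $X$.

Take orthonormal coordinates $(t,s)$ in which $I_i\subset\{s=0\}$, $t$ increases towards $a_{i+1}$, and $t(b_i)<0<t(a_i)$. Near $I_i$, consider the vector field
\[
 V=\big(g(t)-sf'(t),\ f(t)+s\,h(t)\big).
\]
We require that $f,g,h$ vanish for $t\le0$, that $g'$ and $h$ are positive for $t>0$, and that $f=0$, $g'=e^{-1/t}$, $h=e^{-2/t}$ for small $t>0$. We can also arrange that $V(x)=x-a_i+c_i$ near each vertex $a_i$, where $c_i$ has component $1$ along $I_i$ and component $2$ along $I_{i-1}$. Then the three fields fit together.

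On a thin neighborhood $W$ of $Z$, the symmetric part of the planar differential $DV$ is positive definite where $t>0$. Hence $V$ has positive divergence along every $p$-plane there. By the first variation formula, a compact minimal submanifold of $W$ with boundary in $U=\{t<0\}$ stays in $\{t\le0\}$. \qed
\end{example}

\begin{proof}[Proof of Theorem \ref{th:proper}]
Let $\rho$ be a strongly $(n-1)$-plurisubharmonic Morse exhaustion function, and put $X_a=\{\rho>a\}$. We claim that $(X_{a+1})^*=X_a$, where the operation $*$ is performed in the manifold $X_a$.

Otherwise, $\rho$ attains its maximum on $Y=X_a\setminus(X_{a+1})^*$ at some point $x_0$. If $d\rho(x_0)\ne0$, set $f=\rho$. If $d\rho(x_0)=0$, consider $f=\rho-\eta|x|^2+\ell$ in coordinates centered at $x_0$, with $\eta>0$ small and $\ell$ a much smaller linear function. Then $f|_Y$ has a local maximum near $x_0$. As $\ell$ varies, the unique critical point of $f$ near $x_0$ sweeps out a neighborhood of $x_0$. This neighborhood is not contained in $Y$, since $\rho$ has no local maxima. So for some $\ell$ the local maximum is at a regular point. In both cases, $\Hess_f$ has positive trace on $\ker df$ at the maximum point, and hence on some $p$-plane in $\ker df$. This contradicts $(*)$ and proves the claim.

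Shrinking $\Sigma$ slightly and adding a constant to $\rho$, we may assume that $\Sigma$ is a foldable minimal sheet in $X_0$. Let $S^0$ be its fold. Suppose that $S^k$ is a sheet without boundary whose active region lies in $X_k$. By the claim and Lemma \ref{lem:star}, we can apply the compact case of Theorem \ref{th:glue} to $S^k$, using foldable children which lie in $X_k$ and have boundary in $X_{k+1}$. Join the boundary of each perturbed child to a second copy of that child, as in a fold. This gives a sheet $S^{k+1}$ without boundary whose active region lies in $X_{k+1}$.

Everything that was added lies in $X_k$. Near $\{\rho\le k\}$, the sheet $S^{k+1}$ is as close to $S^k$ as we wish in the smooth topology. If the approximations are close enough, the sequence $S^k$ converges to a properly immersed minimal submanifold which approximates $\Sigma$.
\end{proof}

\section{The disc formula}\label{sec:disc}

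Assume for now that $\phi\colon X\to\R$ is continuous. For a minimal sheet $\Sigma$, let $h_\Sigma$ be the harmonic function on $\Sigma$ with boundary values $\phi$. Define
\[
 \hat u(j)=\inf\{h_\Sigma(o):\ \Sigma\ \text{a minimal sheet tangent to}\ j\},\qquad j\in G.
\]
This function is upper semicontinuous by Lemma \ref{lem:perturb}(a). The next lemma expresses the fact that the necks absorb the harmonic measure.

\begin{lemma}\label{lem:absorb}
Let $S$ be a sheet such that the component $D$ of $S\setminus\mathring A$ containing $o$ misses $bS$. Let $\chi$ be a smooth function on $X$ with $\hat u\circ\gamma_S<\chi$ on $A$, and let $h$ be the harmonic function on $D$ with boundary values $\chi$. Then $\hat u(\gamma_S(o))\le h(o)$.
\end{lemma}

\begin{proof}
We apply the compact case of Theorem \ref{th:glue} to $S$, with $U=X$ and with $\Kcal$ a small neighborhood of $\gamma_S(A)$. The children $\Sigma$ can be taken from a precompact family on which $h_\Sigma(o)<\chi(o)-2\eta$ for some $\eta>0$. Fix $0<r_1<r_0$ such that $h_\Sigma<\chi(o)-\eta$ on $\{|y|\le r_1\}$ for all of them. Let $M=M_\eps$ be the resulting minimal sheet. It is tangent to $\gamma_S(o)$, so it suffices to prove that $\limsup_{\eps\to0}h_M(o)\le h(o)$.

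The functions $h_M$ are uniformly bounded. Along any convergent sequence of children with $\eps\to0$, they subconverge away from $o$ to a bounded harmonic function with boundary values $\phi$. The singularity at $o$ is removable, so this function is $h_\Sigma$ for the limit child $\Sigma$. Hence, for small $\eps$ we have $h_M<\chi(x_i)$ on the sphere $\{|y|=r_1\}$ of the child at $x_i$, for every $i$.

Cut the children off along these spheres, and call the remaining manifold $M'$. Modify $\chi|_S$ away from $A\cup D$ so that it exceeds $\sup h_M$ near $bS$. Let $\tilde\chi$ be a uniformly Lipschitz function on $M'$ which equals $\chi$ on $S$ outside the balls $\{|y|\le4d\}$, and which equals $\chi(x_i)$ on the lower half of $N_i$ for $|y|\le2d$ and on the upper half and the child. The function $v=\max\{h_M-\tilde\chi,0\}$ vanishes on $bM'$. Testing $\Delta h_M=0$ with $v$ gives
\[
 \int_{M'}|\nabla v|^2\le\int_{M'}|\nabla\tilde\chi|^2\le C.
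\]

Let $N_i'$ be the union of $N_i$ and the remaining part of the child. It is uniformly bi-Lipschitz to a piece of $\Ccal_i$. Along a meridian of this piece, $\int|y|^{1-p}\lesssim\eps^{2-p}$. Let $R_i$ be the annulus $\{d\le|y|\le2d\}$ on the lower end. Since $v$ vanishes on the upper boundary of $N_i'$, the Cauchy--Schwarz inequality along meridians gives
\[
 \int_{R_i}v^2\lesssim d^p\eps^{2-p}\int_{N'_i}|\nabla v|^2=\eps\int_{N_i'}|\nabla v|^2.
\]
Extend $v$ from $S\setminus\bigcup_i\{|y|<d\}$ to all of $S$, increasing its energy by at most a constant factor. The Poincar\'e inequality on balls of radius $Cd$ around the sites now yields $\int_Av^2\lesssim\eps+d^2$. Together with the energy bound, this shows that $v\to0$ in $L^2(bA)$.

We have $h_M\le\chi+v$ on $bD\subset bA$. The metric of $M$ converges to that of $S$ uniformly on $D$ and smoothly near $o$. The harmonic extensions of $v|_{bD}$ to $D$ have bounded energy, and each of their weak limits is harmonic with zero trace. So they tend to zero at $o$. The harmonic extensions of $\chi|_{bD}$ tend to $h$. The maximum principle completes the proof.
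\end{proof}

\begin{proof}[Proof of Theorem \ref{th:disc}]
Let $\phi$ be continuous. We first show that $\hat u(x,P)$ does not depend on $P$. Suppose that $\hat u(x,P)<c$ and that $Q$ is adjacent to $P$. Apply Lemma \ref{lem:turn} with $\mathcal O=\{\hat u<c\}$, and then Lemma \ref{lem:absorb} with $\chi=c$. This gives $\hat u(x,Q)\le c$, and the assertion follows by using chains of adjacent planes. By Lemma \ref{lem:balls}, the common value is $u(x)$. So $u$ is upper semicontinuous, and small discs show that $u\le\phi$.

Suppose that $\chi$ is smooth, $\chi\ge u$ near $x$, $\chi(x)=u(x)$, and $\tr_P\Hess_\chi(x)<0$ for some $P$. Then $\chi$ is strictly superharmonic on a small minimal disc tangent to $(x,P)$. Apply Lemma \ref{lem:absorb} to the fold of this disc and to $\chi+\eta$, and let $\eta\to0$. We obtain $u(x)\le h(o)<\chi(x)$, where $h$ is the harmonic extension of $\chi|_{bD}$. This contradiction shows that $u$ is $p$-plurisubharmonic.

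An upper semicontinuous $\phi$ is the limit of a decreasing sequence of continuous functions. By monotone convergence, their envelopes decrease to $u$. Hence $u$ is again $p$-plurisubharmonic, and $u\le\phi$.

Finally, let $v\le\phi$ be $p$-plurisubharmonic. The restriction theorem of Harvey and Lawson \cite{HL2} states that an upper semicontinuous $p$-plurisubharmonic function on a Riemannian manifold is subharmonic, or identically $-\infty$, on every connected minimal $p$-dimensional submanifold. Therefore $v(x)\le\int v\,d\omega_F\le\int\phi\,d\omega_F$ for every minimal immersion $F\colon\Ball\to X$ with $F(0)=x$. This gives $v\le u$.
\end{proof}

\end{document}
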